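# Elementary generation of SL₂ over two-dimensional Laurent polynomial rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $SL_2(\mathbb Z[t,t^{-1}])$ is generated by elementary matrices, and hence is finitely generated. For a field $K$, we prove that $SL_2(K[x^{\pm1},y^{\pm1}])$ is generated by elementary matrices if and only if $K$ is a finite prime field. For $K=\mathbb F_q$ of characteristic $p$, the elementary subgroup is normal with quotient $\mathbb F_q/\mathbb F_p$. The proofs use a reduction theory for rank two vector bundles on the projective line over a principal ideal domain.

## 1. Introduction

For a commutative ring $R$, let $E_2(R)$ be the group generated by the elementary matrices $e_{12}(r),e_{21}(r)$. Let $GE_2(R)$ be generated by these and the invertible diagonal matrices. The natural map $SL_2(R)/E_2(R)\to GL_2(R)/GE_2(R)$ is a bijection.

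Serre [Se] described $GL_2$ over rings of functions on curves by means of trees and vector bundles. Parshin [P] introduced trees over two-dimensional local fields with a view to the corresponding theory for algebraic and arithmetic surfaces. For the surfaces with coordinate rings $\mathbb Z[t^{\pm1}]$ and $\mathbb F_q[x^{\pm1},y^{\pm1}]$, it has not even been known whether $SL_2$ is finitely generated.

**Previous results.**

- Cohn [C] showed that $SL_2\ne E_2$ over $\mathbb Z[t]$ and $K[x,y]$. Suslin [Su] showed that $SL_n=E_n$ for $n\geq3$ over polynomial and Laurent polynomial rings over $\mathbb Z$ or a field.
- Bachmuth and Mochizuki [BM, Theorem 1] proved that if $D$ is a domain but not a field, then every generating set of $SL_2(D[x^{\pm1},y^{\pm1}])$ contains infinitely many elements outside $E_2$. This left the cases $\mathbb Z[t^{\pm1}]$ and $K[x^{\pm1},y^{\pm1}]$.
- The group $SL_2(\mathbb Z[t^{\pm1}])$ is not finitely presented [KM], is not of type $FP_2$ [BW], and has infinitely generated $H_2$ [K]. Its elementary generation is Problem MA1 of [BMS]. Its finite generation is recorded as open in [BW] and in [A, Remark 3.12], where the same questions are raised for $\mathbb F_q[x^{\pm1},y^{\pm1}]$.
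- Abramenko asked for which fields, if any, $SL_2=E_2$ over $K[x^{\pm1},y^{\pm1}]$. Ionin and Semidetnov [IS], building on [A], showed that equality fails if $K$ has a nontrivial discrete valuation. They list $\mathbb F_p$, $\overline{\mathbb F}_p$, $\overline{\mathbb Q}$ and $\mathbb C$ as open cases.

We answer these questions.

**Theorem A.** $SL_2(\mathbb Z[t^{\pm1}])=E_2(\mathbb Z[t^{\pm1}])$. This group is generated by $e_{12}(1)$, $e_{21}(1)$, $e_{12}(t)$ and $e_{21}(t^{-1})$.

For $\lambda\in K$ put
$$C_\lambda=I+\lambda\begin{pmatrix}-(x-1)(y-1)&(x-1)^2\\-(y-1)^2&(x-1)(y-1)\end{pmatrix}.$$

**Theorem B.** Let $K$ be a field and $R=K[x^{\pm1},y^{\pm1}]$.

1. $C_\lambda\in E_2(R)$ if and only if $\lambda\in\mathbb Z\cdot1$.
2. If $K$ is algebraic over $\mathbb F_p$, then $E_2(R)$ is normal in $SL_2(R)$, and $\lambda\mapsto C_\lambda$ induces an isomorphism $K/\mathbb F_p\cong SL_2(R)/E_2(R)$.

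Thus $SL_2(R)=E_2(R)$ if and only if $K$ is a finite prime field.

The group $E_2$ of a Laurent polynomial ring over $\mathbb Z$ or $\mathbb F_q$ is finitely generated, as one sees by conjugating with diagonal matrices. Together with [BM], this gives a complete classification.

**Corollary C.** Let $R$ be a Laurent polynomial ring in finitely many variables over $\mathbb Z$ or a field $K$. Then $SL_2(R)=E_2(R)$ exactly when $R$ is $\mathbb Z$, $\mathbb Z[t^{\pm1}]$, $K$, $K[t^{\pm1}]$ or $\mathbb F_p[x^{\pm1},y^{\pm1}]$. If the coefficient ring is $\mathbb Z$ or $\mathbb F_q$, then $SL_2(R)$ is finitely generated exactly when $\dim R\le2$.

**Method.** We extend the trivial rank two bundle on $\operatorname{Spec}D[t^{\pm1}]$ to $\mathbb P^1_D$. Such extensions give vertices of the product of two trees used in [BW]. To each generically trivial extension we attach a height, which plays the role of the second Chern class, and we apply peak reduction to it.

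Descent is governed by the restrictions $L_0,L_\infty$ of the bundle to $t=0,\infty$. Localized at a prime of $D$, each of these determines a vertex of one of Parshin's trees. Over $\mathbb Z$, Minkowski's theorem connects the descending directions (§3). The main difficulty is with moves that preserve the height (§5). The obstruction in Theorem B is the holonomy of a flat connection on the graph of bundles (§7).

## 2. Planes and heights

In this section $D$ is any principal ideal domain, with fraction field $F$. Put
$$R=D[t^{\pm1}],\qquad A=F[t^{\pm1}],\qquad M=R^2\subset A^2.$$
We write $\doteq$ for equality up to $D^\times$, and $\langle v,w\rangle$ for the $F$-span.

A **plane** is the $F$-span $V$ of an $A$-basis of $A^2$. Thus $A^2=\bigoplus_k t^kV$. There is an integer $\kappa(V)$ such that $\det(v,w)=[v,w]\,t^{\kappa(V)}$, with $[v,w]\in F$, for all $v,w\in V$. We measure covolumes of $D$-lattices in $V$ by $[\ ,\ ]$. They lie in $F^\times/D^\times$. All our constructions are compatible with replacing $V$ by $tV$, and with the action of $GL_2(R)$.

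A **cusp** of $V$ is a submodule $\xi=Av$ with $0\ne v\in V$. By Gauss's lemma, $\xi\cap M=Rs_\xi$ for some $s_\xi\in V$, unique up to $D^\times$. Define lattices
$$L_0(V)=\{v\in V: M\text{ meets }v+tV[t]\},$$
$$L_\infty(V)=\{v\in V: M\text{ meets }v+t^{-1}V[t^{-1}]\}.$$
Let $\xi_0$ and $\xi_\infty$ denote generators of $\xi\cap L_0$ and $\xi\cap L_\infty$.

**Lemma 1.** The lattices $L_0$ and $L_\infty$ have covolume $1$.

*Proof.* Lift a basis of $L_0$ to $z,z'\in M\cap V[t]$. By successive approximation, every element of $M$ is a $D((t))$-combination of $z$ and $z'$. Hence $\det(z,z')$ is a unit of $D((t))$, and its lowest coefficient is a unit of $D$. The argument for $L_\infty$ is symmetric. ∎

Put $W_N(V)=V\oplus\dots\oplus t^NV$. Let $\Lambda_N\subset V$ be the lattice of $t^N$-coefficients of elements of $M\cap W_N(V)$. Then $M\cap V=\Lambda_0\subset\Lambda_1\subset\cdots$, and $\Lambda_N=L_\infty$ for large $N$. The **height** of $V$ is
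$$H(V)=\prod_{k\ge0}\operatorname{covol}\Lambda_k=\operatorname{covol}(M\cap W_N(V))\qquad(N\gg0).$$
It is a nonzero element of $D$, defined up to units. It has the same prime divisors as $\operatorname{covol}\Lambda_0$. In particular, it is a unit exactly when $V$ is spanned by a basis of $M$.

For distinct cusps $\xi,\eta$ of $V$, define the **slope** $\delta_V(\xi,\eta)=[\xi_0,\eta_\infty]$. Also put
$$i(V,\xi)=\sup\{k\geq1: M\text{ meets }\xi_0+tF[t]\xi_0+t^kV[t]\},$$
$$j(V,\eta)=\sup\{k\geq1: M\text{ meets }\eta_\infty+t^{-1}F[t^{-1}]\eta_\infty+t^{-k}V[t^{-1}]\}.$$

**Lemma 2.** Let $v=\xi_0$, $w=\eta_\infty$, $\delta=[v,w]$, $i=i(V,\xi)$ and $j=j(V,\eta)$. For $k\ge0$ put $V_k=\langle v,t^kw\rangle$.

(a) $L_0(V_k)\cap\xi\subset Dv$, with equality exactly when $k<i$. Likewise $L_\infty(V_k)\cap\eta\subset Dt^kw$, with equality exactly when $k<j$.

(b) For $1\le k\le\min(i,j)$,
$$L_\infty(V_k)\cap\xi=Dv/\delta,\qquad L_0(V_k)\cap\eta=Dt^kw/\delta,\qquad H(V_k)\doteq\delta^kH(V).$$
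In particular $\delta_{V_k}(\eta,\xi)\doteq1/\delta$.

*Proof.* Part (a) follows from $tV_k[t]=tF[t]v+t^{k+1}V[t]$ and its analogue at $\infty$. By (a) and induction, it suffices to prove (b) for $k=1$.

By the definitions, $L_0(V_1)\cap\eta$ is $t$ times the projection of $L_0(V)$ to $Fw$ along $Fv$. That projection is $Dw/\delta$ by Lemma 1. The computation at $\infty$ is the same.

For the height, take $N$ large and put
$$W=W_N(V)\oplus Ft^{N+1}w=W_N(V_1)\oplus Fw.$$
Give volume $1$ to the basis of $W$ formed by the vectors $t^lv$ and $t^lw/\delta$. The projection of $M\cap W$ to $Ft^{N+1}w$ is $Dt^{N+1}w$, so $\operatorname{covol}(M\cap W)\doteq\delta H(V)$. Its projection to $Fw$ is $Dw/\delta$, so the same covolume is $H(V_1)$. ∎

**Coordinates.** By Lemma 1 and elementary divisors, there are $m\in D$ and an *adapted basis* $f_1,f_2$ with
$$L_0=Df_1+Df_2,\qquad L_\infty=Dmf_1+Df_2/m.$$
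For coprime $u,v\in D$, let $[u:v]$ be the cusp $\xi$ with $\xi_0=uf_1+vf_2$. Then
$$\xi_\infty\doteq\frac{m}{\gcd(u,m^2)}\,\xi_0,\qquad \delta([u:v],[u_1:v_1])\doteq\frac{m(uv_1-u_1v)}{\gcd(u_1,m^2)}.\tag{1}$$

Put $U=(D/m^2)^\times/D^\times$. The cusp $[u:v]$ has **type $0$** if $u$ is prime to $m$, and its **invariant** is then $u\in U$. It has **type $\infty$** if $m^2\mid u$, and its invariant is then $v^{-1}\in U$.

The common stabilizer $\Gamma$ of $L_0$ and $L_\infty$ consists of the matrices in $GL_2(D)$ whose upper right entry is divisible by $m^2$. It is transitive on the cusps of each type. The upper left entry gives a homomorphism $\Gamma\to U$, and each element of $\Gamma$ multiplies all invariants by its image in $U$.

## 3. The descending graph

In §§3–6, $D$ is $\mathbb Z$ or $\mathbb F_q[x^{\pm1}]$. Put $|d|=\#(D/d)$ and extend this multiplicatively to $F^\times$. The **level** of $V$ is $|H(V)|$.

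A pair $(\xi,\eta)$ of distinct cusps of $V$ is **descending** if its slope satisfies $|\delta|<1$, and **flat** if $|\delta|=1$. By Lemma 2, the two cusps of a descending pair lie in a common plane of lower level. A cusp is **balanced** if $|\xi_0/\xi_\infty|=1$. Two cusps are **neighbours** if $[\xi_0,\eta_0]$ is a unit. Lemma 1 gives
$$|\xi_0/\xi_\infty|\le|\delta(\xi,\eta)|,\qquad|\eta_\infty/\eta_0|\le|\delta(\xi,\eta)|.\tag{2}$$
Equality holds in the second inequality exactly for neighbours.

The graph of neighbours is connected because $D$ is Euclidean. The neighbours of any vertex span a connected subgraph, because $D$ is additively generated by its units. Hence:

**(F)** The graph of neighbours stays connected when a set of pairwise non-neighbouring vertices is deleted.

Suppose $L_0\ne L_\infty$. Let $\mathcal D(V)$ be the graph whose vertices are the unbalanced cusps and whose edges are the descending pairs. By (2), both cusps in a descending pair are unbalanced. Call $V$ **exceptional** if $D=\mathbb F_q[x^{\pm1}]$ and $m\doteq x-a$ with $a\in\mathbb F_q^\times$.

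**Lemma 3.** The graph $\mathcal D(V)$ is connected unless $V$ is exceptional. For $D=\mathbb F_q[x^{\pm1}]$, it has no isolated vertices, every component contains a cusp of type $0$, and $\Gamma$ acts transitively on the components through $U$.

*Proof for $D=\mathbb Z$.* Two neighbours cannot both be balanced, since then $L_0=L_\infty$. By (F), it suffices to connect two unbalanced neighbours $\xi,\eta$. Use $\xi_0,\eta_0$ as a basis of $V$.

We claim that $L_\infty$ has a nonzero point in the open square $(-1,1)^2$. Otherwise, Minkowski's linear forms theorem gives points $(1,\beta)$ and $(\alpha,1)$ of $L_\infty$ with $|\alpha|,|\beta|<1$. Their determinant $1-\alpha\beta$ is an integer, so $\alpha\beta=0$. Then $\xi_0$ or $\eta_0$ is a primitive vector of $L_\infty$, contrary to assumption.

Choose a primitive point $\zeta_\infty$ of $L_\infty$ in the square. Each of $\xi,\eta$ is equal or adjacent to the cusp $\zeta$.

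*Proof for $D=\mathbb F_q[x^{\pm1}]$.* If $|\xi_0/\xi_\infty|<1$, choose $\eta$ with $[\xi_\infty,\eta_\infty]=1$. Then $(\xi,\eta)$ is descending, so $|\eta_\infty/\eta_0|<1$. Any cusp $\eta$ satisfying this last inequality is adjacent to all its neighbours. One of these has type $0$, by the Chinese remainder theorem. So there are no isolated vertices, every component contains a cusp of type $0$, and $\Gamma$ is transitive on components. Let $\mathcal C$ be the component of the edge joining $[1:0]$ and $[0:1]$.

*Step 1: every invertible residue class modulo a nonzero $f\in D$ contains a prime $\pi$ such that $D^\times\to(D/\pi)^\times$ is onto.*

Let $d>q$ be a prime number. Every prime factor of $(q^d-1)/(q-1)$ is $1$ modulo $d$. So there are at most $d\log q/\log d$ such factors. Hence the proportion of elements of $\mathbb F_{q^d}^\times$ that fail to generate $\mathbb F_{q^d}^\times/\mathbb F_q^\times$ is at most $\log q/\log d$. By Dirichlet's theorem for polynomials [R, Theorem 4.8], the proportion of monic irreducibles of degree $d$ in the given class tends to a positive limit. For large $d$, one of them has a root generating $\mathbb F_{q^d}^\times/\mathbb F_q^\times$.

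*Step 2: a cusp $[u:v]$ with $u\equiv1\pmod{m^2}$ lies in $\mathcal C$.* (This is the familiar primitive root argument. The statement also follows from Vaserstein's theorem [V].)

The matrices $e_{12}(m^2c)$ and $e_{21}(c)$ lie in $\Gamma$ and fix $[1:0]$ or $[0:1]$, so they preserve $\mathcal C$. We may assume $v\ne0$. Using these matrices, replace $u$ by a prime as in Step 1, with $f=m^2v$. Then replace $v$ by a unit, $u$ by $1$, and $v$ by $0$.

Thus the kernel of $\Gamma\to U$ preserves $\mathcal C$. The components are therefore indexed by $U/S$, where the subgroup $S$ consists of the invariants of the cusps of type $0$ in $\mathcal C$.

*Step 3: computation of $S$.* Take $m$ to be a monic polynomial of degree $d$ with $m(0)\ne0$. The group $S$ contains the following elements.

- Every polynomial $g$ prime to $m$ with $\deg g<d$. Indeed, by (1), $[m^2:g]$ is adjacent both to $[1:0]$ and to a cusp of type $0$ with invariant $g^{-1}$.
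- Every $1+Pmc$, where $P$ is a prime dividing $m$ and $c\in D$. Indeed, $[Pmc:1]$ is adjacent both to $[1:0]$ and to $[1+Pmc:1]$.

So $S=U$ as soon as the additive group $\Sigma=\{z\in D/m:1+mz\in S\}$ is all of $D/m$. This group contains the multiples of each $P$, which settles the case where $m$ has two distinct prime factors.

Let $m=P^r$ with $d\ge2$. If $g$ is as above and $m+g$ is reducible in $\mathbb F_q[x]$, then $m+g\in S$, so $1/g\in\Sigma$. For $r\ge2$, we can prescribe $g(0)=-m(0)$ together with any nonzero residue of $g$ modulo $P$. Hence $\Sigma=D/m$. For $r=1$, more than half of the monic polynomials of degree $d$ are reducible. So $\Sigma$ contains more than half of $D/m$, and again $\Sigma=D/m$. ∎

**Lemma 4.** Suppose $L_0\ne L_\infty$.

(a) If $\eta$ is balanced, every component of $\mathcal D(V)$ contains a neighbour of $\eta$.

(b) Let $(\xi,\eta)$ be flat, with $\xi$ unbalanced and $\eta$ not in the component of $\xi$. Put $\varepsilon=[\xi_0,\eta_0]$. For some $c\in D^\times$, the cusp spanned by $\xi_0+c\varepsilon\eta_0$ lies in the component of $\xi$.

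(c) In (b), if $\eta$ is balanced then $\varepsilon$ is a unit. Otherwise $V$ is exceptional, $\varepsilon$ is a prime of degree one different from $m$, and $\delta\doteq\varepsilon/m$. In that case, the component of $\xi$ contains a cusp $\xi'$ with $(\xi',\eta)$ flat and $[\xi'_0,\eta_0]\not\doteq\varepsilon$.

(d) The graph $\mathcal D(V)$ becomes connected when flat pairs of unbalanced cusps are added as edges.

*Proof.* The first assertion of (c) follows from (2).

Suppose first that $V$ is not exceptional, so that $\mathcal D(V)$ is connected. Let $\eta=[u_1:v_1]$ be balanced and put $g=m^2/\gcd(u_1,m^2)$, so $|g|=|m|$. A neighbour $[u:v]$ has $u$ prime to $u_1$. By (1), it can be balanced only if $g\mid u$. In that case $g$ is prime to $u_1$ and to $m^2/g$, so it is associate to the square of a nonunit. Such a square does not divide $2\in\mathbb Z$ or $x-1\in\mathbb F_q[x^{\pm1}]$. Hence for any neighbour $[u:v]$, the neighbour $[u+cu_1:v+cv_1]$ is unbalanced for some $c\in\{1,-1\}$, respectively $c\in\{1,x\}$. This proves the lemma in this case.

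Now let $m=x-a$, and let $p$ be the characteristic. The map $u\mapsto au'(a)/u(a)$ identifies $U$ with $\mathbb F_q/\mathbb F_p$. By Lemma 3, cusps of type $0$ with equal invariants lie in the same component.

A balanced cusp has the form $[mu_1:v_1]$ with $u_1(a)\ne0$. If $[u:v]$ is a neighbour, the neighbours $[u+cmu_1:v+cv_1]$ with $c\in\mathbb F_q$ have type $0$. Their invariants differ from that of $[u:v]$ by $cau_1(a)/u(a)$. This proves (a), and (b) for balanced $\eta$.

If both cusps of a flat pair are unbalanced, then $\xi$ has type $0$ and $\eta$ has type $\infty$, by (2). Choose the adapted basis so that $\eta=[0:1]$. The possible $\xi$ are then the cusps $[x-b:v]$ with $b\ne0,a$, and $\varepsilon\doteq x-b$. Their invariants are represented by $a/(a-b)$, which ranges over $\mathbb F_q\setminus\{0,1\}$. Since $\eta$ is adjacent to $[1:0]$, this proves (d). Adding $\varepsilon\eta_0$ to $\xi_0$ preserves the invariant, which proves (b). Finally, if $\xi$ and $\eta$ lie in different components, then $a/(a-b)\notin\mathbb F_p$. We can then solve $a/(a-b')=a/(a-b)+1$ with $b'\ne0,a,b$, which proves (c). ∎

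## 4. Tight cusps and integrality

A cusp $\xi$ of $V$ is **tight** if $\xi_0\doteq s_\xi\doteq\xi_\infty$. If two tight cusps are neighbours or form a flat pair, their generators are a basis of $M$, so $V$ has level $1$.

Let $I_\xi\subset R$ be the ideal generated by the coordinates of $s_\xi$. It contains a nonzero element of $D$ and is not contained in $PR$ for any prime $P$ of $D$. Hence $h(\xi)=\#(R/I_\xi)$ is finite.

**Lemma 5.** If $\xi$ is a cusp of $V$, then $|H(V)|\ge h(\xi)$. Equality holds exactly when $\xi$ is tight in $V$.

*Proof.* Put $s=s_\xi$ and choose $w\in V$ with $[s,w]=1$. The map $fs+gw\mapsto g$ sends $M$ onto $I_\xi$, with kernel $Rs$. Let $R_N$ be the set of polynomials in $D[t]$ of degree at most $N$, and let $J_N$ be the image of $M\cap W_N(V)$. For large $N$, the map $R_N\to R/I_\xi$ is onto, and
$$|H(V)|=[R_N:J_N]=h(\xi)\,[I_\xi\cap R_N:J_N].$$

Suppose $\xi$ is tight, and let $fs+gw\in M$ with $g\in R_N$. If the lowest term of $f$ has negative degree, its coefficient lies in $D$, because $\xi_0\doteq s$. So this term can be subtracted. Terms of degree above $N$ are removed in the same way. Thus $g\in J_N$, and equality holds.

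Suppose instead that $\xi_0=cs$ with $c\notin D$. Take an element of $M\cap(ct^{-1}s+V[t])$. Its image lies in $I_\xi\cap R_N$ for large $N$, but not in $J_N$. The case $\xi_\infty\not\doteq s$ is symmetric. ∎

**Lemma 6.** Let $h(\xi)>1$. Any two planes in which $\xi$ is tight are joined by a chain of such planes, in which consecutive planes share a non-tight cusp.

*Proof.* Multiply the planes by powers of $t$ so that they contain a fixed generator $s=s_\xi$.

If $s,w$ is a basis of $L_\infty(V)$, then $(\xi,Aw)$ is flat. By Lemmas 2 and 5, $\xi$ is tight in $\langle s,tw\rangle$. The shared cusp $Aw$ is not tight, because the level exceeds $1$. This step raises $\kappa$ by one. Using $L_0$ instead lowers $\kappa$ by one. So $V$ is joined to planes with every value of $\kappa$.

For $c\in D$, the transvection $z\mapsto z+ct^{-k}\det(s,z)s$ preserves $M$. It also preserves every plane that contains $s$ and has $\kappa=k$. Hence $V$ is joined to its image under any product of these transvections.

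It remains to compare $V=\langle s,w\rangle$ and $V'=\langle s,w+fs\rangle$, where $[s,w]=1$ and $f\in A$. We may assume that $f$ has no constant term and no nonzero coefficient in $D$. Suppose its lowest term is $ct^k$ with $k<0$. Since $L_0(V)$ contains a vector $w+\alpha s$, we can choose $z\in M\cap(w+\alpha s+tV[t])$. The lowest coefficient of $z$ with respect to $V'$ is $-cs$. Tightness in $V'$ gives $c\in D$, a contradiction. Terms of positive degree are excluded in the same way. So $f=0$. ∎

**Lemma 7.** Let $O$ be the localization of $D$ at a prime. Let $v,w$ be an $O$-basis of $OL_0(V)$, and let $\rho\in tO[[t]]$. Suppose there are vectors
$$z_r=f_rv+g_rw\in O[t^{\pm1}]^2,\qquad f_r,g_r\in F[t],\quad f_r(0)\in O^\times,$$
with $g_r/f_r\to\rho$ in $F[[t]]$. Then $v+\rho w\in O((t))^2$.

*Proof.* Write $\Delta(\cdot,\cdot)=\det(\cdot,\cdot)/\det(v,w)$. Choose $z\in O[t^{\pm1}]^2\cap(w+tV[t])$. Each $\Delta(z_r,z)$ is a unit of $O[[t]]$. The vectors $z_r/\Delta(z_r,z)$ therefore lie in $O((t))^2$, and so does their limit
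$$y=(v+\rho w)/f,\qquad f=\Delta(v+\rho w,z)\in1+tF[[t]].$$
Both $f$ and $1/f=\Delta(y,w)$ have bounded denominators. On such series, the minimum valuation of the coefficients is additive under products, by Gauss's lemma. It is at most $0$ for both $f$ and $1/f$, so it is $0$ for both. Thus $f\in O[[t]]$, and $fy\in O((t))^2$. ∎

Taking $\rho=0$ at every prime shows that $i(V,\xi)=\infty$ forces $\xi_0\doteq s_\xi$. If $(\xi,\eta)$ is flat, (2) then makes $\xi$ tight. The same argument applies to $j$. So **for a flat pair of non-tight cusps, $i(V,\xi)$ and $j(V,\eta)$ are finite.**

## 5. Flat pairs

Fix a level $n$, with $n>1$ if $D=\mathbb Z$ and $n>q$ otherwise. Let $\sim$ be the equivalence relation on cusps generated by lying in a common plane of level less than $n$. If $V$ has level $n$, each component of $\mathcal D(V)$ lies in one class. By Lemma 5, a cusp that is non-tight in one plane of level $n$ is non-tight in all planes of level $n$ containing it.

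**Proposition 8.** If $(\xi,\eta)$ is a flat pair of non-tight cusps in a plane of level $n$, then $\xi\sim\eta$.

*Proof.* Call $T=(V,\xi,\eta)$ a *bad triple* if $V$ has level $n$, the pair $(\xi,\eta)$ is flat, $\xi$ is unbalanced, $\eta$ is non-tight, and $\xi\not\sim\eta$. Its *depth* is $j(V,\eta)$. Put $\varepsilon(T)=[\xi_0,\eta_0]$. Lemma 4(a) gives:

$(*)$ If $\eta$ is balanced and non-tight in a plane $V$ of level $n$, and some unbalanced cusp of $V$ is inequivalent to $\eta$, then there is a bad triple $(V,\xi',\eta)$.

**Step 1: minimal triples.** Let $(\xi,\eta)$ in $V$ be any counterexample, and use the notation of Lemma 2. For $1\le k\le\min(i,j)$, the plane $V_k$ has level $n$ and $(\eta,\xi)$ is flat in it. In $V_k$, the cusp $\xi$ is balanced exactly when $k<i$, and $\eta$ is balanced exactly when $k<j$. Applying Lemma 2(a) from $V_k$ in the two directions gives
$$j(V_k,\eta)=j-k\ \text{ if }k<j,\qquad j(V_k,\xi)=k\ \text{ if $\xi$ is unbalanced in }V.\tag{3}$$

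If $i<j$, then $(*)$ gives a bad triple in $V_i$ of depth $j-i$. If $j\le i$, then $(V_j,\eta,\xi)$ is bad. So bad triples exist.

From now on let $j$ be the least depth of a bad triple, and call bad triples of this depth *minimal*. For a minimal triple the case $i<j$ is impossible. We obtain two operations on minimal triples.

- The *successor* of $(V,\xi,\eta)$ is $(V_j,\eta,\xi)$. It is minimal by (3), and it has the inverse slope.
- A *turn* replaces $\xi_0$ by $\xi_0+c\varepsilon\eta_0$, as in Lemma 4(b). This vector is primitive, being the image of $\xi_0$ under a transvection of $L_0$. A turn preserves $V$, $\eta$, the slope and $\varepsilon$.

Given a minimal triple $T=(V,\xi,\eta)$, define two sequences of minimal triples. One starts at $T$, and the other at a turn of $T$. In both, each further term is a turn of the successor of the preceding term.

**Step 2: every prime dividing $H(V)$ divides $\varepsilon(T')$ for some term $T'$ of these sequences.**

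Let $P$ be a prime dividing none of the $\varepsilon(T')$, and let $O$ be the localization at $P$. Consider the first sequence $(T_r)$. Let $V^{(r)}$ be the plane of $T_r$, and let $a_r,b_r$ be the generators in $L_0(V^{(r)})$ of its first and second cusps. They form an $O$-basis of $OL_0(V^{(r)})$. With $\varepsilon_r=\varepsilon(T_r)$, Lemma 2(b) gives
$$b_{r+1}\doteq\varepsilon_{r+1}a_r,\qquad a_{r+1}\doteq t^jb_r/\varepsilon_r+c_r\varepsilon_{r+1}^2a_r\qquad(c_r\in D^\times).$$
By induction, $a_r$ and $b_r$ lie in $O[t]a_0+O[t]b_0$, the constant term of $a_r$ lies in $O^\times a_0$, and
$$\det(a_r,b_r)\in O^\times t^{rj}\det(a_0,b_0).$$

Write $a_r=f_r(a_0+\rho_rb_0)$ with $f_r\in O[[t]]^\times$ and $\rho_r\in tO[[t]]$. Then $\rho_{r+1}\equiv\rho_r\pmod{t^{(r+1)j}}$, so the $\rho_r$ converge to some $\rho\in tO[[t]]$.

Choose $z_r\in M\cap(a_r+tV^{(r)}[t])$. Then $z_r\equiv a_r$ modulo $tV[t]$, and $\det(a_r,z_r)/\det(a_0,b_0)$ is divisible by $t^{rj+1}$. So Lemma 7 gives
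$$a_0+\rho b_0\in O((t))^2.$$
The second sequence gives $a_0+c\varepsilon_0b_0+\rho'b_0\in O((t))^2$ in the same way, with $c\in D^\times$ and $\rho'\in tO[[t]]$.

The difference of these vectors is $b_0$ times a unit of $O[[t]]$. Hence $a_0$ and $b_0$ lie in $O((t))^2\cap A^2=O[t^{\pm1}]^2$. Therefore $O\Lambda_0=OL_0$, and $P\nmid H(V)$. This proves Step 2.

**Step 3: conclusion.** Call a minimal triple *special* if its second cusp is unbalanced. For a minimal triple that is not special, $\varepsilon$ is a unit. Since $n>1$, Step 2 shows that special triples exist. By Lemma 4(c), this is impossible for $D=\mathbb Z$, which completes the proof in that case.

Let $D=\mathbb F_q[x^{\pm1}]$, and let $T=(V,\xi,\eta)$ be special. Its slope is $\varepsilon/m$, where $\varepsilon$ and $m$ are distinct primes of degree one.

We first show that $j=1$. Otherwise both $\xi$ and $\eta$ are balanced in $V_1$. Also $L_0(V_1)\ne L_\infty(V_1)$, because $\xi_0/\xi_\infty\doteq\varepsilon/m$ there. An unbalanced cusp of $V_1$ is inequivalent to $\xi$ or to $\eta$. By $(*)$ and (3), there is then a bad triple of depth $1$ or $j-1$, a contradiction.

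Along the two sequences, the slopes therefore alternate between $\varepsilon/m$ and $m/\varepsilon$. The heights alternate between $H(V)$ and $H(V)\varepsilon/m$. By Lemma 4(c), each $\varepsilon(T')$ is either a unit or the numerator of the slope of $T'$. By Step 2, only $m$ and $\varepsilon$ can divide $H(V)$.

Lemma 4(c) lets us replace $\varepsilon$ by a different prime without changing $V$. Hence $H(V)\doteq m^e$, and $e\ge2$ because $n>q$. In particular, the height of every special triple is a prime power.

The odd-numbered terms of our sequences have height $m^{e-1}\varepsilon$, so they are not special. For the even-numbered terms, $\varepsilon(T')$ is a unit or $\varepsilon$. Thus $m$ divides no $\varepsilon(T')$, contradicting Step 2. ∎

**Corollary 9.** In a plane of level $n$, all non-tight cusps are equivalent, and each lies in a plane of lower level.

*Proof.* If $L_0\ne L_\infty$, apply Proposition 8 with Lemma 4(a) and (d). If $L_0=L_\infty$, all pairs of neighbours are flat and no two tight cusps are neighbours, so apply Proposition 8 with (F). There are at least two non-tight cusps, so the last assertion follows from the definition of $\sim$. ∎

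## 6. Generation

Let $G$ be a group with $GE_2(R)\le G\le GL_2(R)$. For $g\in GL_2(R)$ put $\chi(Age_1)=gG$. This is well defined, because triangular matrices lie in $G$. Since $D$ is Euclidean, $\chi$ is constant on the cusps of each plane of level $1$.

Suppose $\chi$ has been extended to the cusps of all planes of level less than $n$, and is constant on each such plane. Suppose also:

$(\mathrm E_n)$ In every plane of level $n$, $\chi$ is defined and constant on the non-tight cusps.

Give each tight cusp of such a plane that constant value. By Lemma 5 this cusp has not been assigned a value before. By Lemma 6 the value does not depend on the plane. So $\chi$ extends to level $n$.

Since $A$ is Euclidean, any two cusps are joined by a chain of planes in which consecutive planes share a cusp. **So if $(\mathrm E_n)$ holds at every stage, then $\chi$ is constant and $G=GL_2(R)$.**

### Proof of Theorem A

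Take $D=\mathbb Z$ and $G=GE_2(R)$. Corollary 9 gives $(\mathrm E_n)$ for all $n>1$, so $SL_2(R)=E_2(R)$. The group generated by the four listed matrices contains $\operatorname{diag}(t,t^{-1})$. It therefore contains all $e_{12}(t^k)$ and $e_{21}(t^k)$. ∎

### Proof of Theorem B(2), assuming B(1)

By passing to a direct limit, we may assume $K=\mathbb F_q$. Take $D=\mathbb F_q[x^{\pm1}]$ and $t=y$. Levels are powers of $q$, so only level $q$ is not covered by Corollary 9.

*Planes of level $q$.* Let $H(V)\doteq x-a$. Then $\Lambda_1=L_\infty$, and $\Lambda_0$ has index $q$ in both $L_0$ and $L_\infty$. Choose $z=z_0+tz_1\in M$ with $z_0\in V$ and $z_1\in L_\infty\setminus\Lambda_0$. If $z_0\in L_\infty$, then $(c+t)z_1\in M$ for some $c\in\mathbb F_q$, and Gauss's lemma gives $z_1\in M$. This is false, so $L_0\ne L_\infty$.

Hence $\Lambda_0=L_0\cap L_\infty$ and $m\doteq x-a$, and the non-tight cusps are exactly the unbalanced ones. Subtracting an element of $\Lambda_0+t\Lambda_0$ and rescaling the adapted basis, we may assume $z=f_1-tf_2/m$. Then $z,f_2$ is a basis of $M$. So $V$ is $GL_2(R)$-equivalent to
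$$X_a=\langle(x-a,\,y),\,e_2\rangle,\qquad f_1=(1,\,y/m),\quad f_2=e_2,\quad m=x-a.$$

For $a,b\in\mathbb F_q^\times$ put $s_{ab}=(x-a,y-b)=mf_1-bf_2$, and
$$C^{ab}_\lambda(z)=z+\lambda\det(s_{ab},z)s_{ab}\qquad(\lambda\in\mathbb F_q).$$
Thus $C^{11}_\lambda=C_\lambda$. These matrices preserve $X_a$, where they have upper left entries $1+\lambda bm$. So they map onto $U$, and they are transitive on the components of $\mathcal D(X_a)$.

The cusps of a descending pair in $X_a$ lie in a common plane of level $1$. Hence the classes in $GL_2(R)/GE_2(R)$ of the non-tight cusps of $X_a$ form the set
$$\Omega_{ab}=\{C_\lambda^{ab}\,GE_2(R):\lambda\in\mathbb F_q\}.$$
This proves $(\mathrm E_q)$ when $G$ is generated by $GE_2(R)$ and all the $C^{ab}_\lambda$. So this group is $GL_2(R)$.

*Normality.* The description of $\Omega_{ab}$ in terms of $X_a$ shows that it does not depend on $b$. Interchanging the variables and the coordinates shows that it does not depend on $a$. Call it $\Omega$. Every $C^{ab}_\lambda$ preserves it.

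An element of $GL_2(R)$ that preserves $X_a$ and the cusp $Ae_2$ fixes one component of $\mathcal D(X_a)$. Since $U$ is abelian, it fixes every component, so it acts trivially on $\Omega$. This applies to $e_{21}(\mathbb F_q[x^{\pm1}])$ and to
$$g_a=\begin{pmatrix}1&0\\(1-y)/a&x/a\end{pmatrix},$$
which fixes $s_{a1}$. By symmetry, $e_{12}(\mathbb F_q[y^{\pm1}])$ and
$$g'_b=\begin{pmatrix}y/b&(1-x)/b\\0&1\end{pmatrix}$$
also act trivially on $\Omega$.

The group generated by these matrices contains $SL_2(\mathbb F_q)$. It therefore contains $e_{21}(\mathbb F_q[y^{\pm1}])$ and $e_{12}(\mathbb F_q[x^{\pm1}])$, then all diagonal matrices, and then all of $GE_2(R)$.

So $GL_2(R)$ preserves $\Omega$, which gives $\Omega=GL_2(R)/GE_2(R)$. Since $GE_2(R)$ acts trivially on this set, it is normal. Thus $\lambda\mapsto C_\lambda$ induces a surjective homomorphism $\mathbb F_q\to SL_2(R)/E_2(R)$. Its kernel is $\mathbb F_p$ by B(1). ∎

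## 7. The obstruction: proof of Theorem B(1)

Over any field, direct multiplication gives $C_1=g_1^{-1}(g'_1)^{-1}g_1g'_1$. So $C_\lambda\in E_2(R)$ for $\lambda\in\mathbb Z\cdot1$. For the converse we may assume that $K$ is algebraically closed. Put $D=K[x^{\pm1}]$ and $t=y$.

### A symbol

We work over $B=D$ and over $B=D((\hbar))$. Put $K_B=K$ and $Z_B=\mathbb Z\cdot1$ in the first case. Put $K_B=K((\hbar))$ and $Z_B=\mathbb Z\cdot1+\hbar K[[\hbar]]$ in the second.

If $m\in D[[\hbar]]$ has nonzero reduction modulo $\hbar$, then $D[[\hbar]]/(m)$ is a finite free $K[[\hbar]]$-module. Moreover, $m$ is associate to a monic polynomial in $x$ with unit constant term (Weierstrass preparation). So in both cases $B$ is a principal ideal domain whose proper quotients are finite-dimensional over $K_B$.

For $m\ne0$ and $u\in(B/m^2)^\times$ define
$$\{m,u\}=\operatorname{Tr}_{(B/m)/K_B}\Big(\frac xu\frac{\partial u}{\partial x}\Big)\in K_B/Z_B.$$
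This is a homomorphism in $u$. It vanishes on $B^\times$, since the units have the form $cx^l$, respectively $c\hbar^kx^l(1+\hbar f)$ with $f\in D[[\hbar]]$.

For coprime $m,m'$ we have the reciprocity law
$$\{m,m'\}+\{m',m\}=0.\tag{4}$$
Indeed, take $m,m'$ to be monic polynomials as above, with roots $a$ and $b$ counted with multiplicity. The left side is represented by
$$\sum_{a,b}\Big(\frac a{a-b}+\frac b{b-a}\Big)=\deg m\cdot\deg m'.$$

### A connection on bundles

Put $M=B[t^{\pm1}]^2$. Consider modules $N_0=gB[t]^2$ with $g\in GL(M)$, up to powers of $t$. Call two classes adjacent if they have representatives $tN_0\subset N_0'\subset N_0$ with $N_0/N'_0\cong B$. This graph embeds in the Bruhat–Tits tree of $\operatorname{Frac}(B)(t)$ at $t=0$, so it is a forest. Define a second forest from the modules $N_\infty=gB[t^{-1}]^2$. Let $\mathcal X_B$ be the square complex which is their product.

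A vertex $E=(N_0,N_\infty)$ is a vector bundle on $\mathbb P^1_B$, defined up to twist. We normalize its fibre degree to be $0$ or $-1$, and call it *even* or *odd* accordingly.

- An even vertex is **good** if its generic fibre is trivial. Its sections then span a plane $V$, with $N_0=M\cap V[t]$ and $N_\infty=M\cap V[t^{-1}]$.
- An odd vertex is **good** if $H^1(E)=0$. By cohomology and base change, $E\cong\mathcal O\oplus\mathcal O(-1)$. So $M$ has a basis $s,w$ such that $s,w$ generate $N_0$ and $s,t^{-1}w$ generate $N_\infty$. We call $As$ its cusp.

Let $E_1$ be a good odd vertex, with $s,w$ as above. An even neighbour $E$ differing from it at $0$ is obtained by adjoining to $N_0$ a vector
$$s'=t^{-1}(\alpha s+mw),\qquad \alpha B+mB=B.\tag{5}$$
Then $H^0(E)=Bs+Bs'$, and $E$ is good exactly when $m\ne0$. In that case $w=(ts'-\alpha s)/m$ lies in $M$. With Lemma 1, this gives
$$L_0=Bs/m+Bs',\qquad L_\infty=Bs+Bs'/m.$$
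So $s/m,s'$ is an adapted basis, and the cusp $\xi$ of $E_1$ has type $0$, with $s_\xi\doteq m\xi_0$. Symmetrically, the cusp $\eta$ of a good odd neighbour differing from $E$ at $\infty$ has type $\infty$, with $s_\eta\doteq m\eta_\infty$.

For a path $E_1,E,E_2$ of good vertices with $E$ even, put
$$\omega(E_1,E,E_2)=\{m,\ \operatorname{inv}(E_2)/\operatorname{inv}(E_1)\}.$$
Here $\operatorname{inv}(E_l)$ is the invariant of the cusp of $E_l$ in the plane of $E$, as in §2. The ratio does not depend on the adapted basis. The **holonomy** of a closed path of good vertices is the sum of $\omega$ over its even vertices. If we fix an adapted basis at each even vertex, holonomy becomes the evaluation of a $1$-cochain.

In the notation of (5), let $\beta s+\gamma s'$ generate $H^0(E_2)$. Then
$$\omega(E_1,E,E_2)=\{m,\beta\}\quad\text{or}\quad-\{m,\gamma\},\tag{6}$$
according as $E_2$ differs from $E$ at $0$ or at $\infty$.

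**Lemma 10.** A square of $\mathcal X_B$ with four good vertices has zero holonomy.

*Proof.* Let $V$ be the plane of one even vertex. Let $\xi$ and $\eta$ be the cusps of its odd neighbours at $0$ and at $\infty$. If $\xi=\eta$, the opposite vertex has generic fibre $\mathcal O(1)\oplus\mathcal O(-1)$ and is not good. So $\xi\ne\eta$, and the opposite vertex has plane $V'=\langle\xi_0,t\eta_\infty\rangle$. In $V'$, the cusp $\eta$ has type $0$ and $\xi$ has type $\infty$.

Let $m,m'$ belong to $V,V'$, and put $\delta=\delta_V(\xi,\eta)$. By Lemma 2, $\delta_{V'}(\eta,\xi)\doteq1/\delta$. Computing $[s_\xi,s_\eta]$ in both planes gives $m^2\delta\doteq m'^2/\delta$. Hence $m'\doteq m\delta$.

By (1), in $V$ we have $\operatorname{inv}(\xi)/\operatorname{inv}(\eta)=m\delta\doteq m'$. In $V'$ we have $\operatorname{inv}(\eta)/\operatorname{inv}(\xi)=m'/\delta\doteq m$. So the holonomy is $\pm(\{m,m'\}+\{m',m\})$, which vanishes by (4). ∎

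**Proposition 11.** Every closed path of good vertices in $\mathcal X_D$ has zero holonomy.

*Proof.* The path lies in a product $Y$ of two finite trees, and so bounds a sum of squares of $Y$. We deform all vertices of $Y$ simultaneously so that they become good.

Let $Q_1,Q_2,Q_3$ be nilpotent matrices spanning $\mathfrak{sl}_2(K)$. For a large integer $J$, put
$$g(c)=\prod_{l=1}^3\ \prod_{|k|\le J}(I+c_{lk}t^kQ_l),\qquad c=(c_{lk})\in\mathbb A^r.$$
Each vertex $E=(N_0,N_\infty)$ of $Y$ gives a family $(g(c)N_0,N_\infty)$ of bundles on $\mathbb P^1$, parametrized by $\mathbb G_m\times\mathbb A^r$. At $c=0$, the Kodaira–Spencer map sends $\partial/\partial c_{lk}$ to the class of $t^kQ_l$. For large $J$, these classes generate the finite $D$-module $H^1(\operatorname{End}E)$, because $H^1(\mathcal O)=0$. So the Kodaira–Spencer map is surjective in a neighbourhood of $\mathbb G_m\times\{0\}$.

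On a reduced stratum of constant splitting type, the family is locally trivial. The tangent spaces of the stratum therefore lie in the kernel of this map. Hence, in that neighbourhood, the locus of type $\mathcal O(a)\oplus\mathcal O(b)$ with $a>b$ has codimension at least $h^1(\operatorname{End})=a-b-1$. This has two consequences.

- For an odd vertex, the components of the locus $\{H^1\ne0\}$ that meet $\mathbb G_m\times\{0\}$ have codimension at least two. So they lie over a proper closed subset of $\mathbb A^r$.
- For an even vertex, the locus of nontrivial bundles contains $\mathbb G_m\times\{c\}$ only for $c$ in a proper closed subset of $\mathbb A^r$.

Choose $c\in(\hbar K[[\hbar]])^r$ which, as a $K((\hbar))$-point, avoids these finitely many subsets. Every nonempty closed subset of $\operatorname{Spec}D[[\hbar]]$ meets $\hbar=0$. So components disjoint from $\mathbb G_m\times\{0\}$ have empty preimage in $\operatorname{Spec}D[[\hbar]]$. It follows that all deformed vertices are good over $D((\hbar))$. By Lemma 10, the deformed path has zero holonomy in $K((\hbar))/(\mathbb Z\cdot1+\hbar K[[\hbar]])$.

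It remains to specialize to $\hbar=0$. By Nakayama's lemma, the deformed odd vertices of the original path have $H^1=0$ over $D[[\hbar]]$. They are therefore isomorphic to $\mathcal O\oplus\mathcal O(-1)$ over that ring. So the data in (5) and (6), or their counterparts at $\infty$, can be chosen over $D[[\hbar]]$. They reduce modulo $\hbar$ to the corresponding data for the original path.

In particular, $m$ has nonzero reduction, and the relevant element $\beta$ or $\gamma$ is a unit in the finite free $K[[\hbar]]$-algebra $D[[\hbar]]/(m)$. So each trace in (6) lies in $K[[\hbar]]$ and reduces to the original trace. The sum of the original traces therefore lies in $\mathbb Z\cdot1$. ∎

### End of the proof

Call a vertex *split* if it is isomorphic to $\mathcal O^2$ or $\mathcal O\oplus\mathcal O(-1)$. At a split even vertex $m$ is a unit, so $\omega$ vanishes there.

Let $o=(D[t]^2,D[t^{-1}]^2)$. The group $GE_2(R)$ is generated by $GL_2(D)$ and $\operatorname{diag}(1,t)$. The former fixes $o$, and the latter moves $o$ along a split path of length two. Hence for every $g\in GE_2(R)$, a path of split vertices joins $o$ to $go$.

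Let $E$ be the vertex of the plane $X_1=\langle(x-1,y),e_2\rangle$, for which $m=x-1$. It is fixed by $C_\lambda$. Both $E$ and $o$ are adjacent to the split odd vertex
$$E_1=\big(D[t]^2,\ D[t^{-1}]\,t^{-1}e_1+D[t^{-1}]\,e_2\big).$$

Suppose $C_\lambda\in E_2(R)$. Then the path $o,\ E_1,\ E,\ C_\lambda E_1,\ C_\lambda o$ can be closed up through split vertices. Only $E$ contributes to the holonomy. In the adapted basis of $X_1$, the upper left entry of $C_\lambda$ is $1+\lambda(x-1)$. So the holonomy is
$$\{x-1,\ 1+\lambda(x-1)\}=\lambda\in K/(\mathbb Z\cdot1).$$
By Proposition 11, $\lambda\in\mathbb Z\cdot1$. This proves Theorem B(1), and completes the proof of Theorem B. ∎
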